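\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\title{\it Unlikely intersections above special points\\ of mixed Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\End}{\operatorname{End}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\maketitle

\noindent
{\it Abstract}.\,- We prove that a subvariety, of any dimension, of a mixed Shimura variety of abelian type has only finitely many optimal points above the special points of the pure part, apart from points of Mordell-Lang type. This exception disappears for intersections with special curves, such as Ribet curves. We deduce the Zilber-Pink conjecture for all subvarieties of the four-dimensional Poincar\'e biextension, and of the simple Kuga varieties over Shimura curves. The main step is a polynomial height bound on torus torsors over varying CM abelian varieties.

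\tableofcontents

\section{Introduction}

\subsection{Special subvarieties in the fibers}

Let $M$ be a connected mixed Shimura variety and $\pi:M\to S$ the projection to its pure part, which we always assume to be of abelian type. At a suitable level, $M$ is a $\G_m^t$-torsor over an abelian scheme $\cA/S$; we call $t$ its toric rank. Examples are the universal abelian variety, its fibered powers, and the moduli spaces of polarized one-motives. Subvarieties are closed and irreducible, and $X$ always denotes one defined over $\overline\Q$.

A point or a subvariety of $M$ is called {\it solvable} if it lies above a special point of $S$. For a point, this means that its Mumford-Tate group is solvable. Solvable special subvarieties include the torsion cosets in CM fibers and the Ribet curves. The latter are the obstruction to the relative Manin-Mumford conjecture studied by Bertrand, Masser, Pillay and Zannier \cite{BMPZ}, and all the cases left open in Question 2 of that paper concern solvable special subvarieties. Pink's conjecture \cite{Pk} predicts a positive answer to the following general form of their problem.

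\medskip\noindent
{\bf Question} : {\it let $X$ lie in no proper special subvariety of $M$. Does a proper closed subset of $X$ contain its intersections with all the solvable special subvarieties of dimension $<\codim X$?}

\medskip
The closest earlier results are of three kinds.

i) For special subvarieties which dominate the base, the relative Manin-Mumford conjecture is now a theorem of Gao and Habegger \cite{GH2} for abelian schemes, and of Nguyen-Dang \cite{ND} for semi-abelian ones. Barroero, Capuano, Ge and Tropeano \cite{BCGT} treat flat subgroup schemes of abelian schemes, outside a degeneracy locus.

ii) In a single abelian variety, the Zilber-Pink conjecture is proved in \cite{OA}, after the work of Habegger and Pila \cite{HP}. Bertrand and Schmidt \cite{BS} treat a single CM fiber of the Poincar\'e biextension of an elliptic curve.

iii) When the CM fiber varies, the case of special points is the mixed Andr\'e-Oort theorem \cite{Ga1,Ts}; see \cite{Ri} for an extension to Hecke orbits. The case where $X$ is a curve in an abelian scheme is studied by Barroero \cite{Ba} and Ferrigno \cite{Fe}.

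\smallskip
According to \cite{ZP}, Alp\"oge has announced a proof of the whole Zilber-Pink conjecture, which has not been published. We make no use of it.

\medskip
Here the CM fiber varies, and the toric rank and all the dimensions are arbitrary. For a subvariety $Y$ of $M$, let $\langle Y\rangle$ and $\langle Y\rangle_{ws}$ be the smallest special and weakly special subvarieties containing it, and define its defects by
$$\delta(Y)=\dim\langle Y\rangle-\dim Y,\qquad \delta_{ws}(Y)=\dim\langle Y\rangle_{ws}-\dim Y .$$
A subvariety $Y\subset X$ is {\it optimal} if $\delta(Y')>\delta(Y)$ whenever $Y\subsetneq Y'\subset X$, and {\it weakly optimal} if the same holds for $\delta_{ws}$. The Zilber-Pink conjecture says that $X$ has finitely many optimal subvarieties. We say that $x\in X$ is {\it of Mordell-Lang type} if it lies on a subvariety $Y\subset X$ such that
$$\pi(Y)\text{ is a point},\qquad \dim Y>0,\qquad \delta_{ws}(Y)<\delta(x).$$

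\medskip\noindent
{\bf Main Theorem}. {\it Let $X$ be any subvariety of $M$.

\smallskip\noindent
{\bf (A)} All but finitely many of the solvable optimal points of $X$ are of Mordell-Lang type.

\smallskip\noindent
{\bf (B)} $X$ has only finitely many solvable optimal points of defect at most $1$.}

\medskip
This falls short of a complete answer to the Question. For a typical remaining case, take the surface in the fourth fibered power of the universal elliptic curve whose fibers are $C_j\times\{(p_j,q_j)\}$, with $C_j\subset E_j^2$ a curve. One then needs the points of $C_j$ in an $\End(E_j)$-module generated by $p_j$ and $q_j$, for all CM values of $j$ at once. For such cases we only prove that the heights of any infinite set of optimal points grow faster than every power of their degrees (Theorem 1).

\subsection{Cases of Pink's conjecture}

The first corollary concerns all solvable special subvarieties. Its second part applies in particular to the universal abelian variety of any dimension.

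\begin{Corollary}
i) Let $X^{an}$ be the union of the positive dimensional subvarieties $Y\subset X$ with $\delta_{ws}(Y)<\codim X$. Only finitely many points of $X\setminus X^{an}$ lie on a solvable special subvariety of dimension $<\codim X$.

ii) Let $\cA$ be the universal abelian scheme over a special subvariety $S$ of a Siegel modular variety, and assume that its geometric generic fiber is simple. Let $X\subset\cA$ dominate $S$ and not be a torsion multisection. Then the points of $X$ which lie in an algebraic subgroup of dimension $<\codim X$ of a CM fiber are not Zariski dense in $X$.
\end{Corollary}

For special curves, the Question has a positive answer with no further hypothesis.

\begin{Corollary}
If $\delta(X)\ge2$, the intersection of $X$ with the union of all the solvable special curves of $M$ is not Zariski dense in $X$.
\end{Corollary}

When $S$ is a curve, a special subvariety which is not solvable dominates $S$. This leads to complete cases of the conjecture.

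\begin{Corollary}
$X$ has only finitely many optimal subvarieties in each of the following cases~:

i) $\dim S\le1$, $t\le1$ and $\delta(X)\le2$;

ii) $X$ is any subvariety of the Poincar\'e biextension $\cP$ of the universal elliptic curve;

iii) $X$ is any subvariety of an abelian scheme $\cA/S$ as in Corollary 1.ii, with $\dim S=1$.
\end{Corollary}

Question 2 of \cite{BMPZ} is the case of curves in (ii). It is largely covered by \cite{BMPZ,Ba,BS}, and the point of (ii) is that it includes surfaces. The varieties in (iii), for instance Mumford's families, have unbounded dimension.

\subsection{Plan of the paper}

\noindent$\bullet$ Section 2 fixes the notation and lists the results we quote.

\smallskip\noindent$\bullet$ In Section 3, the Pila-Zannier method, in the form given in \cite{HP}, reduces the Main Theorem to a Main Lemma on solvable points~:

\smallskip
\centerline{\bf $x$ is not of Mordell-Lang type $\Rightarrow$ $h(x)$ is at most polynomial in the degree of $x$.}

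\smallskip\noindent$\bullet$ Sections 4 and 5 prove this lemma. Compactifying the set of subgroups by real ones is an idea of Habegger \cite{Ha1}, who made it effective for tori in \cite{Ha2}. Giving different weights to the toric and abelian heights is an idea of K\"uhne \cite{Ku}; see also \cite{ND}. Two further difficulties arise here. The torsor is not a group, and its line bundles may be indefinite. Moreover, all constants must depend polynomially on the fiber.

\smallskip\noindent$\bullet$ Section 6 proves the corollaries.

\section{Notation and quoted results}

\subsection{Coordinates}

We follow \cite{Pth,Ga1}. Our statements are invariant under change of level. Write the group of $M$ as $W\rtimes G$, where $W=U\times V$, the rational vector spaces $U,V$ have weights $-2,-1$, and
$$(u,v)(u',v')=\big(u+u'+\tfrac12\Psi(v,v'),\,v+v'\big)$$
for an alternating map $\Psi:V\times V\to U$. Let $\mathcal D$ be the domain uniformizing $S$. Each point of the domain $\cX$ uniformizing $M$ is uniquely of the form $(u,v)\tau$, with $u\in U_\C$, $v\in V_\R$, $\tau\in\mathcal D$. These domains are open in algebraic varieties $\check{\mathcal D},\check\cX$, and the fiber of $\cX$ above $\tau$ is $W_\C/F^0_\tau W$. We take the level $(U_\Z\times V_\Z)\rtimes\Gamma$, with $\Gamma$ neat and $\Psi(V_\Z,V_\Z)\subset2U_\Z$. The map ${\bf u}:\cX\to M$ is definable in $\R_{an,\exp}$ on a semi-algebraic fundamental set $\mathcal F$, on which $v$ and $\operatorname{Re}u$ are bounded and $\tau$ stays in finitely many Siegel sets \cite{Ga1}.

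For special $\tau$, the special subvarieties of $\cX$ above $\tau$ are the sets
\begin{equation}\label{special}
\gamma\,(U'_\C\times V'_\R)\,\tau=\gamma\,(U'_\C\times V'_\C)\,\tau ,
\end{equation}
where $\gamma\in W(\Q)$, $V'\subset V$ is a rational sub-Hodge structure at $\tau$, and $U'\subset U$ is a rational subspace containing $\Psi(V',V')$. We write $\langle\tilde x\rangle$ for the smallest special subvariety of $\cX$ through $\tilde x$. Its dimension is $\delta({\bf u}(\tilde x))$.

The weakly special subvarieties of $M$ are the images of the components of the fibers of $\psi$, in countably many diagrams of Shimura morphisms
\begin{equation}\label{diagram}
M\longleftarrow M_1\stackrel{\psi}{\longrightarrow}M_2\qquad(M_1\to M\text{ finite},\ \psi\text{ surjective}).
\end{equation}

\begin{Lemma}
Let $x={\bf u}(\tilde x)$ lie on $Y$, and let $\tilde T$ be an irreducible component of ${\bf u}^{-1}\langle Y\rangle_{ws}$ through $\tilde x$. Then
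$\delta(Y)\le\delta_{ws}(Y)+\delta(x)-\dim_{\tilde x}(\langle\tilde x\rangle\cap\tilde T)$.
\end{Lemma}

\begin{proof}
The set $\tilde T$ is a fiber of a Shimura quotient $\cX_1\to\cX_2$ of its special closure $\cX_1$. So $\delta(Y)-\delta_{ws}(Y)\le\dim\cX_2$. By minimality of $\cX_1$, the image of $\tilde x$ lies in no proper special subvariety of $\cX_2$. Hence $\langle\tilde x\rangle$ maps onto $\cX_2$. By homogeneity, all the fibers of this map have dimension $\delta(x)-\dim\cX_2$.
\end{proof}

\subsection{Heights and metrics}

Let $\bar x\in\cA$ be the projection of $x\in M$. Identify $\operatorname{Hom}(U_\Z,\Z)$ with $\Z^t$, with basis $\epsilon_1,\dots,\epsilon_t$. Pushing out $M$ by $\chi\in\Z^t$ gives a symmetric rigidified line bundle $\cN_\chi$ on $\cA$, with Chern class $\pm\chi\circ\Psi$ on the fibers, and a non-zero vector $x_\chi$ of $\cN_\chi$ above $\bar x$. Using the canonical metrics and the usual weights $n_w$ of the places $w$, put
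$$h_\chi(x)=\sum_wn_w\big|\log\|x_\chi\|_w\big| .$$
Since $\log\|x_\chi\|_w$ is linear in $\chi$, this extends to a seminorm in $\chi\in\R^t$. At the given complex place, we write $\ell_\chi(x)=\log\|x_\chi\|=-2\pi\operatorname{Im}\chi(u)$. Then $dd^c\ell_\chi=-c_1(\cN_\chi)$, where $d^c\log|z|=d\arg z/2\pi$.

Fix a symmetric rigidified $L$ on $\cA$ such that all the bundles $L\otimes\bigotimes_k\cN_{\epsilon_k}^{\pm1}$ are relatively ample. On a fiber $A=\cA_s$, let $\omega$ be its invariant Chern form, $\langle\ ,\ \rangle$ its Hermitian form and $\hat h$ its N\'eron-Tate height. For $\psi\in\End(A)_\Q$ of operator norm $\|\psi\|$, the class $\|\psi\|^2L-\psi^*L$ is nef, so that
\begin{equation}\label{op}
\hat h(\psi\bar x)\le\|\psi\|^2\,\hat h(\bar x).
\end{equation}
The Hermitian form of $\cN_\chi$ is $\langle\eta_\chi\cdot,\cdot\rangle$ for a self-adjoint $\eta_\chi\in\End(A)_\Q$, linear in $\chi$. The $\eta_{\epsilon_k}$ have norm at most $1$ and denominators bounded independently of $s$.

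Let $\overline M$ be the fiber product over $\cA$ of the $\mathbb P(\mathcal O\oplus\cN_{\epsilon_k})$, let $D=\overline M\setminus M$, and put $\cL=\mathcal O(D)\otimes L^2$. This bundle is ample over $S$. The map $(u,v)\tau\mapsto(n^2u,nv)\tau$ induces an endomorphism $[n]$ of $\overline M$, with $[2]^*\cL\simeq\cL^4$. The corresponding canonical height on $M$ is
$$h(x)=2\hat h(\bar x)+\sum_kh_{\epsilon_k}(x).$$
Embed $\overline M$ in $\mathbb P^n\times S$ by a power $\cL^k$, and fix an ample height $h_S\ge1$ on the Baily-Borel compactification of $S$. By \cite[Theorem 3.1]{CS}, the height of $x$ in $\mathbb P^n$ is
\begin{equation}\label{CSi}
k\,h(x)+O\big(h_S(\pi(x))\big).
\end{equation}

Fix a smooth convex function $\rho$ on $\R$, with $\rho(r)=|r|$ for $|r|\ge1$ and $\rho''(0)>0$. For a real function $\ell$, put $\vartheta(\ell)=\frac12\rho''(\ell)\,d\ell\wedge d^c\ell\ge0$. For every $a\in\R^t$, the Green function $\sum_k\rho(\ell_{\epsilon_k}+a_k)$ of $D$ defines a smooth metric on $\cL$ over $\overline M_s$. Since $|\rho'|\le1$, its curvature satisfies
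\begin{equation}\label{curv}
c_1(\cL)\ \ge\ \omega+\sum_k\vartheta(\ell_{\epsilon_k}+a_k).
\end{equation}

\subsection{Moderate quantities, and four known theorems}

Fix a number field $K$ over which $X$ and all these data are defined, $M$ having its canonical model. Conjugation over $K$ permutes the special subvarieties, hence preserves defects and optimality. For $x\in X(\overline\Q)$, set
$$\Delta=2\,[K(x):K].$$
A real number is {\it moderate} if its absolute value is at most $\Delta^\kappa$, with $\kappa$ independent of $x$. A tuple of algebraic numbers is {\it small} if it has bounded degree and moderate {\it multiplicative} height. All other heights are logarithmic. The letters $c,c_i$ denote positive constants independent of $x$.

In the first two statements, $s=\pi(x)$ and $A=\cA_s$.

\medskip\noindent
{\bf (CM)} \cite{Ts,PT}. If $s$ is special, then $h_S(s)$ is moderate, and $\tau$ is small for every lift $(u,v)\tau\in\mathcal F$ of $x$. In particular, the Hermitian norm on $V_\R$ at $\tau$ is comparable to a fixed Euclidean norm, up to moderate factors.

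\medskip\noindent
{\bf (End)} \cite{MW,GR,Ma}. If $h_S(s)$ is moderate, then $\End(A)$ has a basis of moderate norm. Moreover, take a bounded number of points of $A$, or of $\G_m$, of moderate degree and height. Then the lattice of $\Z$-linear relations between them has a basis of moderate vectors.

Together with (CM), this gives a basis of $\End(A)\subset\End(V_\Z)$ made of small matrices when $s$ is special.

\medskip\noindent
{\bf (AS)} \cite{Ga2,GK,Ch}. Let $\mathcal Y$ be an irreducible, locally closed, complex analytic subset of $\cX$, and $Y$ the Zariski closure of ${\bf u}(\mathcal Y)$. Then $\delta_{ws}(Y)\le\dim\mathcal Y^{Zar}-\dim\mathcal Y$.

\medskip\noindent
{\bf (WF)} \cite{Ga2,BU,BD}. Optimal subvarieties of $X$ are weakly optimal. The weakly special closures of the weakly optimal subvarieties of $X$ come from finitely many diagrams (\ref{diagram}). This is used only in \S6.

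\section{The strategy}

In this section we prove the following statement, and then isolate what is missing.

\begin{Theorem}
For each $\kappa$, only finitely many solvable optimal points $x$ of $X$ satisfy $h(x)\le\Delta^\kappa$.
\end{Theorem}

Note that an optimal point $x$ is isolated in $X\cap\langle x\rangle$, and is therefore algebraic.

\subsection{Arithmetic bounds for the special closure}

\begin{Proposition}
Let $x\in X(\overline\Q)$ be solvable, with lift $\tilde x=(u,v)\tau\in\mathcal F$, and write $\langle\tilde x\rangle$ in the form (\ref{special}). Let $\phi\in\End(A)_\Q$ be the orthogonal projector with kernel $V'$.

i) We have $\hat h(\phi\bar x)=0$, and $h_\chi(x)=0$ for all $\chi\in\R^t$ vanishing on $U'$.

ii) If $h(x)$ is moderate, then $U'$ and $V'$ have small bases, and $\gamma$ can be chosen small.
\end{Proposition}

\begin{proof}
The space $V'$ is the common kernel of the endomorphisms which kill $\bar x$. Let $B$ be the corresponding abelian subvariety. Choose $v_0\in V_\Q\cap(v+V'_\R)$, with denominator $n$. Then $n\bar x\in B$, so $\hat h(\phi\bar x)=0$.

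Put $(u_1,v_1)=(0,-v_0)(u,v)$, so that $v_1\in V'_\R$. Then $U'$ is the smallest rational subspace which contains $\Psi(V',V')$ and satisfies $u_1\in U_\Q+U'_\C$. We may take $\gamma=(u_0,v_0)$ for any rational $u_0\in u_1+U'_\C$.

Let $\Lambda\subset\Z^t$ be the annihilator of $\Psi(V',V')$. For $\chi\in\Lambda$, the function $\exp(2\pi i\chi(u))$ on $(U_\C\times V'_\R)\tau$ is holomorphic and invariant under the lattice. It defines the unique rigidified trivialization of $\cN_\chi|_B$. By uniqueness, this trivialization is defined over the field of definition of $B$ and is compatible with $[2]$, so it is an isometry at every place. Now $(n^2u_1,nv_1)\tau$ lifts $[n]x$. Hence
$$\xi_\chi=\exp\big(2\pi i\,n^2\chi(u_1)\big)$$
is an algebraic number of degree $O(\Delta)$ and of Weil height $n^2h_\chi(x)/2$. It is a root of unity exactly when $\chi(U')=0$. This proves (i).

Assume that $h(x)$ is moderate. Apply (End) to the images of $\bar x$ under a small basis of $\End(A)$. We find that the annihilator of $\bar x$ has a small basis $(\alpha_k)$, so $V'$ has one too. The vectors $\alpha_kv$ are integral and moderate, so the system $\alpha_kv_0=\alpha_kv$ has a small rational solution $v_0$. Thus $n$ is moderate, and $\Lambda$ has a small basis. By (End) for $\G_m$, the lattice $\{\chi\in\Lambda:\xi_\chi=1\}$ has a small basis $(\chi_k)$. The $\chi_k$ cut out $U'$. Finally, the numbers $n^2\chi_k(u_1)=n^2\chi_k(\operatorname{Re}u_1)$ are moderate integers, so the system $\chi_k(u_0)=\chi_k(u_1)$ has a small rational solution.
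\end{proof}

\subsection{Counting conjugates}

\begin{Proposition}
Let $\mathcal Q$ be a quasi-projective variety over $\overline\Q$, and $\mathcal W\subset\mathcal Q\times\check\cX$ a closed algebraic subset. Let $\Sigma$ be a Galois-stable set of optimal points of $X$. Suppose that for each $x\in\Sigma$ there are a lift $\tilde x\in\mathcal F$ and a small $y\in\mathcal Q$ such that $\mathcal W_y$ coincides with $\langle\tilde x\rangle$ near $\tilde x$. Then $\Delta$ is bounded on $\Sigma$.
\end{Proposition}

\begin{proof}
The set $\mathcal R=\{(y,z)\in\mathcal W:z\in\mathcal F,\ {\bf u}(z)\in X\}$ is definable. The conjugates of $x$ give $\Delta/2$ points of $\mathcal R$ with distinct $z$, whose coordinates $y$ have bounded degree and multiplicative height at most $H=\Delta^\kappa$.

We use the semi-rational counting theorem (\cite[Corollary 7.2]{HP}, in the form of \cite[Theorem 9.1]{DR}). If the number of such points exceeds $c(\varepsilon)H^\varepsilon$, it gives a continuous path $(y(\cdot),z(\cdot)):[0,1]\to\mathcal R$, real analytic on $(0,1)$ and starting at one of them, with $y(\cdot)$ semi-algebraic and $z(\cdot)$ non-constant. Take $\varepsilon=1/(2\kappa)$ and $\Delta$ large. After replacing $x$ by a conjugate, we have $z(0)=\tilde x$.

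Let $Y\subset X$ be the Zariski closure of the path ${\bf u}(z(\cdot))$. It is irreducible, has positive dimension and contains $x$. The path $z(\cdot)$ lies in one component $\tilde T$ of ${\bf u}^{-1}\langle Y\rangle_{ws}$. As $\tilde T$ is open in an orbit of a complex algebraic group, it coincides with its Zariski closure near $\tilde x$. Put $d=\dim_{\tilde x}(\langle\tilde x\rangle\cap\tilde T)$.

Let $\mathcal C\subset\mathcal W$ be the Zariski closure of the whole path. It is irreducible. Its image in $\mathcal Q$ has dimension at most $1$, and its fiber above $y(0)$ has dimension at most $d$ at $\tilde x$. So $\dim\mathcal C\le d+1$, and the Zariski closure $\mathcal C'$ of $z(\cdot)$ also has dimension at most $d+1$. Apply (AS) to a component of $\mathcal C'\cap{\bf u}^{-1}(Y)$ containing $z(\cdot)$. This gives $\delta_{ws}(Y)\le d$. By Lemma 1, $\delta(Y)\le\delta(x)$, which contradicts the optimality of $x$.
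\end{proof}

\noindent{\it Proof of Theorem 1.} Fix $\beta=\frac12\dim V'$ and $\beta'=\dim U'$. Let $\mathcal Q$ parametrize $\tau\in\check{\mathcal D}$, $\gamma\in W(\C)$, vectors $u_1,\dots,u_{\beta'}$ independent in $U_\C$, and vectors $v_1,\dots,v_\beta\in V_\C$ independent modulo $F^0_\tau V$. The sets
$$\mathcal W_y=\gamma\,\Big(\sum\C u_k\times\sum\C v_k\Big)\,\tau$$
form a closed algebraic family. We obtain (\ref{special}) by choosing the $u_k,v_k$ among bases of $U',V'$. By (CM) and Proposition 1.ii, we can take $y$ small. So $\Delta$ is bounded by Proposition 2. Then $h_S(s)$ and $h(x)$ are bounded, and Northcott's theorem applies. \qed

\subsection{The missing height bound}

\noindent
{\bf Main Lemma}. {\it There is a constant $\kappa$ such that $h(x)\le\Delta^\kappa$ for every solvable point $x\in X(\overline\Q)$ which is not of Mordell-Lang type.}

\medskip\noindent
{\bf Theorem 1 $+$ Main Lemma $\Rightarrow$ Main Theorem.} Part (A) is immediate. For (B), let $x$ be of Mordell-Lang type, with $\delta(x)\le1$. Then $x$ lies on a positive dimensional $Y\subset X$ with $\delta_{ws}(Y)=0$. Lemma 1 gives $\delta(Y)\le\delta(x)$, so $x$ is not optimal. \qed

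\section{Two tools}

\subsection{A height inequality}

Call a projective variety over $\overline\Q$ {\it tame} if its degree and its height are moderate. By Zhang's theorem on successive minima \cite{Zh}, a variety of moderate degree is tame if and only if it has a Zariski dense set of points whose heights have a common moderate bound. By the arithmetic B\'ezout theorem, the components of an intersection of two tame varieties are tame.

\begin{Lemma}
Let $Y\subset\mathbb P^n\times\mathbb P^{n'}$ be tame, of dimension $e\ge1$. Let $H_1,H_2$ be the two hyperplane classes and $h_1,h_2$ the two heights. Assume that $d_0=H_2^e\cdot Y>0$, and put $d_1=H_1H_2^{e-1}\cdot Y$. Then each $y\in Y(\overline\Q)$ lies on a tame proper subvariety of $Y$, or satisfies
$$h_1(y)\le3en\,\frac{d_1}{d_0}\,h_2(y)+\text{(a moderate number)}.$$
\end{Lemma}

\begin{proof}
Choose a finite linear projection of ${\rm pr}_2(Y)$ onto $\mathbb P^e$ with moderate integer coefficients. It gives a morphism $z:Y\to\mathbb P^e$. We may assume that $X_0(y)\ne0$ in $\mathbb P^n$. It suffices to treat each of the $n$ functions $w=X_i/X_0$, with the constant $3e$ in place of $3en$. In this proof, $h$ is the Weil height.

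The closure of the image of $(w,z)$ in $\mathbb P^1\times\mathbb P^e$ is a tame hypersurface. Its equation $P$ has moderate height, degree $p\ge1$ in $w$ and degree $q$ in $z$, with $q/p\le d_1/d_0$. If $q=0$, then $w$ is a constant of moderate height. Otherwise put $k=3eq$.

We look for $R\ne0$, of degree $<2p$ in $w$ and homogeneous of degree $k-q$ in $z$, such that $RP$ has no term in $w^i$ for $p\le i<2p$. There are $p\binom{k+e}{e}$ linear equations in $2p\binom{k-q+e}{e}$ unknowns, and
$$\binom{k-q+e}{e}\Big/\binom{k+e}{e}\ge(1-q/k)^e\ge\frac23 .$$
So there is a solution, and by Cramer's rule one of moderate height. Write $RP=w^{2p}G-F$, with $F,G$ of degree $<p$ in $w$. Then $G\neq0$, and $P$ does not divide $G$. If $G$ vanishes at $y$, then $y$ lies on a tame proper subvariety of $Y$. If not, $w^{2p}=F/G$ at $y$, whence
$$2p\,h(w(y))\le p\,h(w(y))+k\,h(z(y))+\text{(a moderate number)}.\qedhere$$
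\end{proof}

\subsection{Masses at the toric boundary}

Let $Y\subset M_s$ have dimension $e$. Choose a resolution $\tilde Y$ of its closure in $\overline M_s$, on which the inverse image $E=\bigcup E_\alpha$ of $D$ is a simple normal crossing divisor. We need no bound for this resolution. There are vectors $n_\alpha\in U_\Z$ such that, with local equations $z_\alpha$ for the $E_\alpha$,
$$\ell_\chi=\sum_\alpha\chi(n_\alpha)\log|z_\alpha|+\text{(a smooth function)}\qquad(\chi\in\R^t).$$
Put $E_I=\bigcap_{\alpha\in I}E_\alpha$, with $E_\emptyset=\tilde Y$.

\begin{Lemma}
Let $\chi_1,\dots,\chi_j\in\R^t$, with $0\le j\le e$. Put $m_\alpha=(\chi_l(n_\alpha))_l\in\R^j$ and $m_I=(m_\alpha)_{\alpha\in I}$. For a smooth semipositive $(1,1)$-form $\nu$ on $\tilde Y$ and $a\in\R^j$, set
$$\mu(a)=\int_Y\nu^{e-j}\wedge\bigwedge_{l=1}^j\vartheta(\ell_{\chi_l}+a_l).$$
If $a$ lies in no proper subspace spanned by some of the $m_\alpha$, then
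$$\lim_{R\to+\infty}\mu(Ra)=\sum_I|\det m_I|\int_{E_I}\nu^{e-j},$$
where $I$ runs over the sets of cardinality $j$ such that $a$ lies in the positive cone spanned by $m_I$. In particular, for every $I$ of cardinality $j$,
\begin{equation}\label{mass}
\sup\mu\ \ge\ |\det m_I|\int_{E_I}\nu^{e-j}.
\end{equation}
\end{Lemma}

\begin{proof}
By a partition of unity, we work in a polydisc with coordinates $z_1,\dots,z_e$. Put $m_\alpha=0$ if $z_\alpha$ does not define a component of $E$. We have
$$\bigwedge_l2\,\partial\ell_{\chi_l}=\sum_I\sigma_I\wedge\bigwedge_{\alpha\in I}\frac{dz_\alpha}{z_\alpha}.$$
The sum is over the $I$ for which $m_I$ is linearly independent, the $\sigma_I$ are smooth, and $\sigma_I=\det m_I$ if $|I|=j$. The integral $\mu(Ra)$ is the square of an $L^2$-seminorm of this form, whose weight is bounded and supported where
\begin{equation}\label{supp}
-\sum_\alpha m_\alpha\log|z_\alpha|=Ra+O(1).
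\end{equation}

Consider the squared seminorm of the term of index $I$. Fix non-zero values of the $z_\alpha$ with $\alpha\notin I$, and integrate first over the other variables. By (\ref{supp}), $(\log|z_\alpha|)_{\alpha\in I}$ stays in a set of bounded diameter. So the inner integral is bounded, uniformly in $R$ and in the fixed variables. It vanishes for large $R$, unless $a$ lies in the cone spanned by $m_I$. In that case $|I|=j$, the vector $a$ is interior to the cone, and $z_\alpha\to0$ on the support for all $\alpha\in I$. Since $\int\rho''=2$, the change of variables by $m_I$ gives the factor $|\det m_I|^2/|\det m_I|$. By dominated convergence, the squared seminorm tends to the announced term, or to $0$.

It remains to treat the cross term of two different sets $I,I'$ of cardinality $j$. Take $\alpha\in I'\setminus I$. The term of index $I$ has mass $O(\varepsilon^2)$ on $|z_\alpha|<\varepsilon$, while the mass of the other one on $|z_\alpha|\ge\varepsilon$ tends to $0$. By the Cauchy-Schwarz inequality, the cross term tends to $0$.

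For (\ref{mass}), take a general $a$ in the cone spanned by $m_I$.
\end{proof}

\section{Proof of the Main Lemma}

Let $x$ be solvable and not of Mordell-Lang type. Put $s=\pi(x)$, $A=\cA_s$ and $b=\delta(x)$. Call a subvariety of $M_s$ tame if its closure in $\mathbb P^n$ is. By (CM), the components of $X_s$ are tame. We prove the following claim.

\medskip\noindent
{\it Let $Y\subset X_s$ be a tame subvariety through $x$, of dimension $e\ge1$. Then $h(x)$ is moderate, or $x$ lies on a tame proper subvariety of $Y$.}

\medskip\noindent
A tame point has moderate height by (\ref{CSi}). So the Main Lemma follows after at most $\dim X$ applications of the claim. Intersection numbers on $Y$ are taken on its closure.

\subsubsection*{Step 1 : real subgroups}

In the notation of Proposition 1, put $\beta=\frac12\dim V'$ and $r=t-\dim U'$, so that $b=\beta+t-r$. Let $\mathcal K$ be the compact set of pairs $(\phi,\chi)$, where $\phi\in\End(A)_\R$ is an orthogonal projector whose kernel has complex dimension $\beta$, and $\chi=(\chi_1,\dots,\chi_r)$ is an orthonormal family in $\R^t$ such that every $\chi_l\circ\Psi$ vanishes on $\ker\phi$. The last condition is equivalent to
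\begin{equation}\label{iso}
(1-\phi)\,\eta_{\chi_l}\,(1-\phi)=0\qquad(1\le l\le r).
\end{equation}
Since $\End(A)$ has a small basis, $\mathcal K$ is defined in $\End(V_\R)\times\R^{tr}$ by equations of bounded degree with moderate integer coefficients. Put $N_\phi=\phi^*\omega$.

\begin{Lemma}
For each $(\phi,\chi)\in\mathcal K$, the form $N_\phi+\sum_ld\ell_{\chi_l}\wedge d^c\ell_{\chi_l}$ is positive definite at some smooth point of $Y$.
\end{Lemma}

\begin{proof}
Let $U''\subset U_\R$ be the common kernel of the $\chi_l$. Then $W''=U''\times\ker\phi$ is a subgroup of $W(\R)$. The sets
$$\gamma\,(U''_\C\times\ker\phi)\,\tau=\gamma\,W''_\C\,\tau\qquad(\gamma\in U_\C\times V_\R)$$
are complex algebraic varieties of dimension $b$. They are the leaves of a real analytic foliation of the fiber of $\cX$, which descends to $M_s$. The functions $\phi(v)$ and $\ell_{\chi_l}$ are constant on each leaf. By a dimension count, the tangent space to the leaves is the kernel of our form.

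Suppose that the form is degenerate at all smooth points of $Y$. On an open subset where its rank is constant, the leaves cut $Y$ in complex manifolds of positive dimension. By (AS), each point of this open subset lies on a positive dimensional $Y_1\subset Y$ with $\delta_{ws}(Y_1)\le b-1$.

For a diagram (\ref{diagram}), consider the locus in the inverse image of $Y$ where the restriction of $\psi$ has local fiber dimension at least $\max(1,\dim M_1-\dim M_2-b+1)$. Its image in $Y$ is Zariski closed. These countably many closed sets cover our open subset, so one of them is $Y$. In particular it contains $x$. Then $x$ is of Mordell-Lang type, contrary to our hypothesis.
\end{proof}

\subsubsection*{Step 2 : polynomials with no common zero on $\mathcal K$}

We use the notation of \S4.2. For $J\subset\{1,\dots,r\}$ and $I$ of the same cardinality $j\le e$, put
$$P_{I,J}(\phi,\chi)=\det\big(\chi_l(n_\alpha)\big)_{l\in J,\,\alpha\in I}\ \int_{E_I}N_\phi^{\,e-j},\qquad Q(\phi,\lambda)=(\lambda N_\phi+\cL)^e\cdot Y .$$

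\begin{Lemma}
i) The $P_{I,J}$ and $Q$ are polynomials of bounded degree with moderate integer coefficients.

ii) Let $(\phi,\chi)\in\mathcal K$, and let $i$ be the maximal rank of $N_\phi$ on $Y$. Then $P_{I,J}(\phi,\chi)\ne0$ for some $I,J$ of cardinality $e-i$.
\end{Lemma}

\begin{proof}
i) An effective cycle of dimension $k$ and moderate degree on $A$ has moderate volume. By the comparison of norms in (CM), its class in $\bigwedge^{2k}V_\Z$ has moderate coordinates. Applying this to the images in $A$ of general linear sections of $Y$ gives the assertion for $Q$.

Now assume that $P_{I,J}$ is not identically zero. Then $\bigwedge_{\alpha\in I}n_\alpha\ne0$, and $\int_{E_I}\omega^{e-j}$ is a positive integer. Apply (\ref{mass}) with $\nu=\omega$ and any $j$ of the characters $\epsilon_k$. By (\ref{curv}), we get
$$\big|\det(\epsilon_k(n_\alpha))\big|\int_{E_I}\omega^{e-j}\le\cL^e\cdot Y .$$
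Hence both $\bigwedge n_\alpha$ and the degree of the direct image of $E_I$ in $A$ are moderate. This proves (i).

ii) Put $j=e-i$. The conclusion of Lemma 4 holds on a dense open set, by real analyticity. So there are a smooth point $y_0$ and a set $J$ of cardinality $j$ such that $N_\phi^i\wedge\bigwedge_{l\in J}d\ell_{\chi_l}\wedge d^c\ell_{\chi_l}>0$ at $y_0$. The function $\mu$ of Lemma 3, for $\nu=N_\phi$ and $(\chi_l)_{l\in J}$, is then positive at $a=(-\ell_{\chi_l}(y_0))_l$. By Lemma 3, it suffices to prove that $\mu$ is constant.

By (\ref{iso}), $dd^c\ell_{\chi_l}$ restricts to zero on the kernel of $N_\phi$. As $N_\phi$ has rank at most $i$ on $Y$, we have $N_\phi^i\wedge dd^c\ell_{\chi_l}=0$ on $Y$. Therefore $2^j\mu(a)$ is the value at $k=0$ of
\begin{equation}\label{np}
\int_YN_\phi^i\wedge\bigwedge_{l\in J}\big(dd^c\rho(\ell_{\chi_l}+a_l)+k\omega\big).
\end{equation}
For large $k$, each factor indexed by $l$ extends to a closed positive current on $\tilde Y$, in the class $k(\omega+E)$ and smooth outside $E$. Changing $a_l$ changes its potential by a bounded function. The mass outside $E$ of a product of such currents is finite and depends only on their singularity types \cite[Theorem 1.16]{BEGZ}. So (\ref{np}) is independent of $a$ for large $k$. It is a polynomial in $k$, since the terms of its expansion are dominated by products of the same kind. Hence it is independent of $a$ for $k=0$ too.
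\end{proof}

\subsubsection*{Step 3 : a moderate weight}

Let $C\ge1$ be an integer, independent of $x$, to be fixed in Step 5. In the situation of Lemma 5.ii, $Q(\phi,\lambda)$ has degree at most $i$ in $\lambda$. So for each $(\phi,\chi)\in\mathcal K$ there are $\lambda\ge1$ and $I,J$, of some cardinality $j$, such that
\begin{equation}\label{key}
\lambda^{e-j+1}\,|P_{I,J}(\phi,\chi)|>2C\,Q(\phi,\lambda).
\end{equation}
This condition is open. By compactness, there is a $\lambda_0$ such that we can always take $\lambda\le\lambda_0$.

We claim that $\lambda_0$ can be taken moderate. The admissible values of $\lambda_0$ form a half-line. It is defined by a first order formula in a bounded number of variables, involving finitely many polynomials of bounded degree with moderate integer coefficients. Eliminate the variables by cylindrical decomposition. At each step, every new polynomial is built from at most two old ones, by truncation, differentiation and subresultants. Hence degrees stay bounded and coefficients stay moderate, whatever the number of polynomials. The endpoint of the half-line is a root of one of the final non-zero polynomials, so it is moderate.

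From now on, $\phi$ is the projector of Proposition 1, and $\chi$ is an orthonormal basis of the annihilator of $U'$. Choose a moderate $\lambda$ and $I,J$ satisfying (\ref{key}). Approximate $\phi$ by a self-adjoint $\phi'\in\End(A)_\Q$ and $\chi_l$ by $\chi'_l\in\Q^t$, and replace $\lambda$ by a nearby rational number $\ge1$. Our polynomials have moderate derivatives near this point, and $Q\ge1$. So we can choose all denominators moderate and still have
\begin{equation}\label{key2}
\|\phi'-\phi\|\le\lambda^{-1},\qquad|\chi'_l-\chi_l|\le\lambda^{-1},\qquad\lambda^{e-j+1}|P_{I,J}(\phi',\chi')|>C\,Q(\phi',\lambda).
\end{equation}

\subsubsection*{Step 4 : a morphism to a fixed torsor}

Let $\mathcal B={\rm add}^*L\otimes{\rm pr}_1^*L^{-1}\otimes{\rm pr}_2^*L^{-1}$ on $\cA\times_S\cA$. On the fibered power $\cA^{2r+2}$, with coordinates $y_0,\dots,y_r,y'_0,\dots,y'_r$, let $M'$ be the $\G_m^r$-torsor attached to the line bundles
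$$\mathcal B(y_0,y_l)\otimes\mathcal B(y'_0,y'_l)\qquad(1\le l\le r).$$
It depends only on $r$. We give it a compactification, a boundary $D'$, a bundle $\cL'$ and a height $h'$ as in \S2.2, with a power of the exterior product of copies of $L$ in place of $L$.

Put $\eta_l=\eta_{\chi'_l}$, and define elements of $\End(A)_\Q$ by
$$\psi_0=\lambda\phi',\qquad\psi_l=\eta_l(2-\phi'),\qquad\psi'_0=1,\qquad\psi'_l=\lambda(1-\phi')\eta_l(1-\phi').$$
By (\ref{iso}) and (\ref{key2}), {\it all of them except $\psi_0$ have norm $O(1)$}. Expanding along $v=\phi'v+(1-\phi')v$ gives
$$\operatorname{Re}\langle\psi_0v,\psi_lv\rangle+\operatorname{Re}\langle\psi'_0v,\psi'_lv\rangle=\lambda\langle\eta_lv,v\rangle .$$
Choose a moderate integer $m\ge1$ such that the $m\psi_l$, $m\psi'_l$ and $\chi^*_l=2\lambda m^2\chi'_l$ are all integral. The pull-back of the $l$-th bundle of $M'$ under $(m\psi,m\psi'):A\to A^{2r+2}$ has the same Hermitian form as $\cN_{\chi^*_l}$. Both are symmetric, so they become isomorphic when we double $m$. We obtain a morphism
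$$f:M_s\to M'_s$$
above $(m\psi,m\psi')$, acting on the tori by $\chi^*$ and preserving the canonical metrics.

By Proposition 1.i, (\ref{op}) and (\ref{key2}), we have $\hat h(\psi_0\bar x)\le\hat h(\bar x)$ and $\lambda h_{\chi'_l}(x)\le h(x)$. Therefore
\begin{equation}\label{small}
h'(f(x))\le c\,m^2\Big(\sum_{l=0}^r\big(\hat h(\psi_l\bar x)+\hat h(\psi'_l\bar x)\big)+\lambda\sum_{l=1}^rh_{\chi'_l}(x)\Big)\le c_1m^2\,h(x).
\end{equation}

\subsubsection*{Step 5 : degrees, and conclusion}

Let $Y'\subset\overline M_s\times\overline{M'_s}$ be the closure of the graph of $f|_Y$. Since $|\chi_l^*|\le c\lambda m^2$, the divisor $c\lambda m^2D-D'$ is effective on the normalization of $Y'$. The abelian part of $\cL'$ pulls back to a form bounded by $c\,m^2(\lambda^2N_{\phi'}+\omega)$. So
$$c\,\lambda m^2(\lambda N_{\phi'}+\cL)-\cL'$$
is the sum of an effective class and a nef class. As $\cL$, $\cL'$ and $N_{\phi'}$ are nef, $Y'$ has moderate degree, and
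\begin{equation}\label{upper}
\cL\cdot\cL'^{\,e-1}\cdot Y'\le c_2\,(\lambda m^2)^{e-1}\,Q(\phi',\lambda).
\end{equation}
Also, $f$ sends points of moderate height to points of moderate height. Hence $Y'$ is tame.

By (\ref{curv}) on $M'$, for every $a$ the bundle $\cL'$ has a smooth metric whose curvature on $Y$ is at least $\lambda^2m^2N_{\phi'}+\sum_{l\in J}\vartheta(\ell_{\chi_l^*}+a_l)$. So (\ref{mass}) and (\ref{key2}) give
\begin{equation}\label{lower}
\cL'^{\,e}\cdot Y'\ \ge\ (\lambda^2m^2)^{e-j}(\lambda m^2)^j\,|P_{I,J}(\phi',\chi')|\ >\ C\,\lambda^{e-1}m^{2e}\,Q(\phi',\lambda).
\end{equation}

Apply Lemma 2 to the point $(x,f(x))$ of $Y'$. By (\ref{upper}) and (\ref{lower}), $d_1/d_0\le c_3/(Cm^2)$. If this point lies on a tame proper subvariety of $Y'$, then $x$ lies on a tame proper subvariety of $Y$. Otherwise, by (\ref{CSi}) and (\ref{small}),
$$h(x)\le\frac{c_4}{C}\,h(x)+\text{(a moderate number)}.$$
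The constant $c_4$ does not depend on $C$. We take $C\ge2c_4$, and $h(x)$ is moderate. This proves the claim, the Main Lemma and the Main Theorem. \qed

\section{Proof of the corollaries}

\subsection{Passing to quotients}

The following reduction is standard; compare \cite{HP,BD}. Suppose that a Zariski dense set of points $x\in X$ lie on positive dimensional weakly optimal subvarieties $Y_x$. By (WF), we may assume that all the $\langle Y_x\rangle_{ws}$ come from one diagram (\ref{diagram}). We lift $X$ and the $Y_x$ to $M_1$, replace $M_1$ by $\langle X\rangle$ and $M_2$ by its image, and put $X_2=\overline{\psi(X)}$. Each $Y_x$ is a component of a fiber of $\psi|_X$. Outside a proper closed subset, it has dimension $\dim X-\dim X_2$. The fibers of a surjective Shimura morphism all have the same dimension, so
\begin{equation}\label{quot}
\delta(X_2)=\delta(X)-\delta_{ws}(Y_x),\qquad\delta(\psi(x))\le\delta(Y_x)-\delta_{ws}(Y_x).
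\end{equation}

\begin{Lemma}
Let $\delta(X)\ge2$, and let $\Sigma\subset X$ be a Zariski dense set of points, each of which lies on a subvariety of $X$ of defect $\le1$. Then, after finitely many such operations, the image of $\Sigma$ contains infinitely many optimal points of defect $\le1$ of the image of $X$.
\end{Lemma}

\begin{proof}
We prove this with any bound $d<\delta(X)$ in place of $1$, by induction on $\dim X$. The hypothesis cannot hold if $X$ is a point. Each $x\in\Sigma$ lies on an optimal $Y_x$ of defect $\le d$. If infinitely many of the $Y_x$ are points, we are done. Otherwise (\ref{quot}) shows that $X_2$, which has smaller dimension, satisfies the hypothesis with the bound $d-\delta_{ws}(Y_x)$.
\end{proof}

These operations preserve abelian type and solvability, and do not increase $\dim S$ or $t$.

\subsection{Corollaries 1 and 2}

Corollary 2 follows from Lemma 6 and Part (B) of the Main Theorem.

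For Corollary 1.i, let $x\notin X^{an}$ satisfy $\delta(x)<\codim X$. Every positive dimensional $Y\subset X$ through $x$ has $\delta(Y)\ge\delta_{ws}(Y)>\delta(x)$. So $x$ is optimal and not of Mordell-Lang type, and Part (A) applies.

In Corollary 1.ii we have $\langle X\rangle=\cA$, and it suffices to show that {\it $X^{an}$ is not Zariski dense}. Suppose that it is. Enlarge the subvarieties which make up $X^{an}$ to weakly optimal ones. By (\ref{quot}), we get a Shimura quotient $\psi$ of $\cA$, with positive dimensional fibers, such that $\delta(X_2)>0$. Let $N$ be its kernel. If $N\cap V=0$, then $N$ centralizes $V$, so the fibers of $\psi$ are finite, because $S$ lies in a Siegel variety. Hence $N\cap V\ne0$, and $N\supset V$ by simplicity. Then $\psi$ factors through $S$. Since $X$ dominates $S$, we get $X_2=M_2$, a contradiction. \qed

\subsection{Corollary 3}

\begin{Proposition}
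If $\dim S\le1$ and $t\le1$, every $X\subset M$ has only finitely many optimal subvarieties of defect $\le1$.
\end{Proposition}

\begin{proof}
An optimal subvariety of $X$ is optimal in every intermediate subvariety. By induction on $\dim X$ and Lemma 6, it is therefore enough to treat optimal points. The solvable ones are finite in number by the Main Theorem. For any other one, $\langle x\rangle$ is a curve, finite over $S$. Its lift in $\mathcal F$ is $\tilde x=\gamma\tau$ with $\gamma\in W(\Q)$, and $\langle\tilde x\rangle=\gamma\mathcal D$. In particular, $\bar x$ is torsion.

Suppose that there are infinitely many such points. We may assume that they are Zariski dense in $X$, and then $\delta(X)\ge2$. We first show that $h_S(\pi(x))$ is bounded, for those in a dense open subset. This is clear if $\pi(X)$ is a point. Otherwise let $X'$ be the closure of the image of $X$ in $\cA$. By \cite[Proposition 1.3, Theorem 1.4]{GH1}, there are two possibilities. Either $h_S\le c(1+\hat h)$ on a dense open subset of $X'$, as required. Or, after a finite base change and an isogeny, $X'$ is the sum of a constant subvariety and a torsion coset. In the second case, $X'$ has dense torsion points, so it is a torsion coset by the Manin-Mumford theorem. Then $\delta(X)\le t\le1$, which is excluded.

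By (End), the order $n$ of $\bar x$ is now moderate. The point $[n]x$ is a root of unity in the fiber $\G_m^t$ above the origin. It has degree at most $\Delta$, hence moderate order. So $\gamma$ has a moderate denominator, and it is small because $\tilde x\in\mathcal F$. Proposition 2, for the family $\mathcal W_\gamma=\gamma\check{\mathcal D}$, bounds $\Delta$. Thus only finitely many $\gamma$ occur. Each gives finitely many isolated points of $X\cap{\bf u}(\gamma\mathcal D)$, and this contradicts density.
\end{proof}

A proper optimal subvariety of $X$ has defect $<\delta(X)$. So Proposition 3 gives Case (i).

In Case (ii), $\dim\cP=4$. By Proposition 3, there only remain the optimal points of defect $2$ of a curve $X$ with $\langle X\rangle=\cP$. Such a curve meets each CM fiber in a finite set, so it has no solvable point of Mordell-Lang type. Its solvable optimal points are therefore finite in number, by Part (A). The other ones lie on special surfaces which dominate the modular curve, and $X$ meets the union of these surfaces in a finite set by \cite[Corollary 2.i]{BMPZ}.

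In Case (iii), we argue by induction on $\dim X$. A proper special subvariety of $\cA$ is solvable or is a torsion multisection. If $X$ lies in a CM fiber, the assertion is the abelian Zilber-Pink theorem \cite{OA}. If it lies in a torsion multisection, the assertion is trivial. So let $\langle X\rangle=\cA$, and let $Y\neq X$ be optimal. If $\langle Y\rangle$ is a torsion multisection, then $\delta(Y)\le1$, and Proposition 3 leaves finitely many possibilities. Otherwise $Y$ is solvable, and $X$ dominates $S$. Then $Y$ lies in $X^{an}$, which is not dense by \S6.2, or is one of the finitely many points of Corollary 1.i. So all these $Y$ lie in a proper closed subset of $X$, and the induction hypothesis applies to its components. \qed

\end{document}
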